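\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}
\usepackage[ruled]{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[breaklinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{clm}{Claim}

\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\poly}{\mathsf{poly}}
\DeclareMathOperator{\enc}{enc}

\title[Context unification in linear and logarithmic space]{Context unification is in nondeterministic linear space, and in logarithmic space for a fixed number of variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A context is a term with one hole. Context unification asks whether an equation between terms, whose unknowns stand for terms and contexts, has a solution. Je\.z showed that this problem is in $\PSPACE$. We show that it is in nondeterministic linear space, counted in bits and independently of the arities of the letters.

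We also show that a satisfiable equation of size $n$ with $d$ distinct variables, over a fixed signature, has a solution of size $g(d)\,n^{\Oh(d)}$, where $g$ is doubly exponential. The exponent of $n$ is optimal up to a constant factor. We deduce that for every fixed $d$ context unification is in deterministic logarithmic space, and hence in polynomial time. This covers word equations, for which polynomial time was known only up to two variables. The size bound is proved by cutting a solution at aperiodic patterns, so that the occurrences of each variable are cut in almost the same way.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Context unification}
A ground context is a ground term in which one leaf is a hole, written $\Omega$. It is applied to a term by filling the hole. The sides of a context equation are built from letters of a finite signature, individual variables, which denote ground terms, and context variables, which denote ground contexts. For example, the solutions of $X(f(a,b))=f(X(a),b)$ are the powers of $f(\Omega,b)$. \emph{Context unification} is the problem of deciding whether such an equation has a solution.

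The problem goes back to Comon~\cite{Comon} and Schmidt-Schau\ss~\cite{SS}. It lies between word equations, which are decidable~\cite{Makanin}, and second-order unification, which is not~\cite{Goldfarb}. The results closest to ours are the following:
\begin{itemize}
\item the exponent of periodicity of a minimal solution is at most exponential~\cite{SSSexp};
\item the case of two context variables is decidable~\cite{SSStwo};
\item the case of one context variable is in $\NP$~\cite{GGST}, and some of its subcases can be solved in polynomial time~\cite{GTS};
\item when one side is ground and the number of context variables is fixed, the problem can be solved in polynomial time~\cite{GGS};
\item the whole problem is in $\PSPACE$, as shown by Je\.z~\cite{Jez}, see also the journal version~\cite{JezJACM}. The nondeterministic algorithm of~\cite{Jez} uses $\Oh(n^2k^2)$ bits for an equation with $n$ symbols over a signature of maximal arity $k$.
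\end{itemize}

Let $m$ be the number of bits of the input and $d$ the number of distinct variables, of both kinds together. In this paper we show that:
\begin{enumerate}
\item a satisfiable equation has a solution of size at most $(k+1)\cdot 2^{2^{\poly(d)}}\cdot n^{6d+2}$ (Theorem~\ref{thm:size});
\item context unification is in nondeterministic space $\Oh(m)$ (Theorem~\ref{thm:linear});
\item context unification is in deterministic space $\Oh(d^2\log m)+2^{\poly(d)}$ (Theorem~\ref{thm:log}).
\end{enumerate}
The number of occurrences of the variables is not restricted. Since $d$ counts individual variables too, the last result is incomparable with that of~\cite{GGST}. We do not settle whether the unrestricted problem is in $\NP$.

\subsection{Connections to word equations}
Word equations are the context equations over unary letters and one constant. They are $\NP$-hard, in $\PSPACE$~\cite{PlaPSPACE}, and in nondeterministic linear space~\cite{JezLinear}. Theorem~\ref{thm:linear} extends the last bound from words to terms, with a different and shorter proof. Membership in $\NP$ would follow from a singly exponential bound on the shortest solution~\cite{PR}; it is open even when each variable occurs at most twice, see~\cite{Yonemoto}.

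Word equations with one variable can be solved in linear time~\cite{JezOne}, and those with two variables in polynomial time~\cite{CP,DP}. For a larger fixed number of variables Je\.z gave a nondeterministic linear space algorithm~\cite{JezWords}. To our knowledge, not even membership in $\NP$ was known for three variables. Theorems~\ref{thm:size} and~\ref{thm:log} give solutions of polynomial length, and a logarithmic space algorithm, for every fixed number of variables.

\subsection{Cutting and reassembling}
The size bound rests on an idea of Plandowski~\cite{PlaNEXP}: cut a solution into blocks by a local rule, and replace equal blocks by equal smaller ones. A local rule may cut different occurrences of a variable differently near their boundaries. With the usual rules, the number of these differences grows with the number of occurrences. We give a rule for trees that produces only $\Oh(d)$ differences per variable.

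The admissible replacements are then the solutions of a system of context equations, which we call the \emph{local system}. It may have many equations, but they have only $\poly(d)$ different shapes. By linear algebra, as in Guba's proof of Ehrenfeucht's conjecture~\cite{Guba}, $\poly(d)$ of the equations imply the rest, and such a subsystem has a small solution. Hence a solution in which all values are very large can be made smaller. So some variable has a small value; we substitute it and repeat.

The linear space bound is simpler. We implement the algorithm of~\cite{Jez} with $\Oh(\log n)$ bits per symbol, and run it on a compressed form of the input that has $\Oh(m/\log m)$ symbols.

\subsection{Outline}
Section~\ref{sec:trees} concerns ground trees and the periods of contexts. In Section~\ref{sec:cu} we define the problem, reduce it to a fixed signature and bound the periodic parts of minimal solutions. The cutting rule and the local system are described in Section~\ref{sec:cut}, and the size bound is derived in Section~\ref{sec:size}. Section~\ref{sec:main} contains both algorithms.

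\section{Cutting of trees}\label{sec:trees}
\subsection{Labelled trees and their blocks}
Ground terms are viewed as ordered labelled trees. In this section all letters have arity at most $2$. The \emph{size} $|t|$ of a term or context is its number of nodes, not counting the hole. The \emph{spine} of a context is the path from the root to the hole, and the subterms hanging from it are the \emph{side terms}.

A context is \emph{elementary} if the hole is a child of the root. Every context is, in a unique way, a composition of elementary ones, so we treat contexts as words. The \emph{length} of a context is the number of its elementary factors; it should not be confused with the size.

A context $c$ \emph{occurs} at a node if the subtree at this node is $ct$ for some $t$, called the \emph{argument}. We identify the occurrence with its $|c|$ nodes. We shall use the following observation.
\begin{enumerate}
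\item[$(*)$] A connected set of nodes that meets an occurrence, and is not contained in it, contains the parent of its root or the root of its argument.
\end{enumerate}

A set $K$ of nodes of a forest is \emph{closed} if it contains the lowest common ancestor of any two of its nodes from the same tree. Closing a set at most doubles its size. Let $K$ be closed and let $w$ be a root or a child of a node of $K$. If the subterm at $w$ avoids $K$, it is the \emph{block} at $w$. Otherwise this subterm has a unique topmost node from $K$, and the \emph{block} at $w$ is the context, possibly empty, that leads from $w$ to that node. The at most two nodes of $K$ directly above and below a block \emph{bound} it. A tree has at most $2|K|+1$ blocks. Contexts are cut in the same way, by closed sets that contain the hole.

Fix an integer threshold $\theta\ge1$. A node is \emph{heavy} if its subterm has size at least $\theta$. It is a \emph{fork} if it has two heavy children, and a \emph{link} if it has exactly one. A forest of size $N$ has at most $N/\theta$ forks, since they are fewer than the lowest heavy nodes. The \emph{label} of a link is the elementary context leading from it to its heavy child. Labels have size at most $\theta$, and the labels of different links occupy disjoint sets of nodes. The links form disjoint downward paths.

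\subsection{Periods and markers}
A nonempty context $p$ is a \emph{period} of $c$ if $c$ is a prefix of a power of $p$. A context is \emph{$\kappa$-periodic} if it has a period of size at most $\kappa$.

A \emph{text} is a word of elementary contexts of size at most $\theta$, in which at most one position is a wildcard. The wildcard has size $\theta$ and matches any elementary context of size at most $\theta$, separately in each occurrence of a pattern. Distances in texts and along paths of links are measured by size, not by length. The second part of the next lemma is in the spirit of~\cite{BB}.

\begin{lemma}\label{lem:sparse}
Let $\beta$ be a nonempty context that is not $\kappa$-periodic.
\begin{enumerate}[\upshape(i)]
\item In a text without a wildcard, any two occurrences of $\beta$ start more than $\kappa$ apart.
\item In any text, the first and the last of any three occurrences of $\beta$ start more than $\kappa$ apart.
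\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that two occurrences start at most $\kappa$ apart, with a shift of $Q$ positions. They overlap, as $|\beta|>\kappa$, and the prefix of $\beta$ of length $Q$ has size at most $\kappa$. If the overlap contains no wildcard, this prefix is a period of $\beta$, a contradiction. This proves (i).

For (ii), let the consecutive shifts be $q$ and $q'$, with $Q=q+q'$. We may assume that all three occurrences cover the wildcard, the last one at its position $i$. Comparing the occurrences in pairs, we get, whenever the indices are in range,
\[
\beta[x]=\beta[x+q]\ \ (x\ne i+q'),\qquad
\beta[x]=\beta[x+q']\ \ (x\ne i),\qquad
\beta[x]=\beta[x+Q]\ \ (x\ne i).
\]
The first two equalities give $\beta[i]=\beta[i+q]=\beta[i+Q]$. So the third holds without exception, and we reach the same contradiction.
\end{proof}

\begin{definition}
A \emph{marker} of \emph{scale} $\kappa\ge\theta$ is a context $\mu=\alpha\gamma\beta$ such that $|\mu|\le84\kappa$, $|\gamma|\ge\theta$, and neither $\alpha$ nor $\beta$ is $\kappa$-periodic.
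\end{definition}

\begin{lemma}\label{lem:marker}
Let $R\ge\theta$ and let $W$ be a context of size at least $100R$. Suppose that its elementary factors have size at most $\theta$ and its $\theta$-periodic factors have size at most $R$. Then some factor of $W$ of size at most $84R$ is a marker.
\end{lemma}
\begin{proof}
Choose a factor $\alpha\gamma\beta$ with $40\theta\le|\alpha|,|\beta|<41\theta$ and $\theta\le|\gamma|<2\theta$, such that the parts of $W$ before and after it both have size greater than $R$. If neither $\alpha$ nor $\beta$ is $\theta$-periodic, this factor is a marker of scale $\theta$.

Otherwise one of them has a period of size at most $\theta$, say of length $\ell$. Extend it to a maximal factor $Y$ with a period of length $\ell$. Then $40\theta\le|Y|\le R$, so $Y$ is preceded and followed in $W$ by elementary contexts $c$ and $c'$. Put $\kappa=|Y|/40$ and write $Y=Y_1\gamma'Y_2$, where $|Y_1|,|Y_2|\ge18\kappa$ and $|\gamma'|\ge\theta$.

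Suppose that $Y_2c'$ has a period of size at most $\kappa$ and length $q$. As $|Y_2|>\kappa+\theta$, the length of $Y_2$ exceeds $q+\ell$. Hence $c'$ equals the factor $q$ positions earlier, then the one $q+\ell$ positions earlier, and then the one $\ell$ positions earlier. This contradicts the maximality of $Y$. By symmetry, $cY_1$ is not $\kappa$-periodic either. So $(cY_1)\gamma'(Y_2c')$ is a marker of scale $\kappa$ and size at most $42\kappa\le2R$.
\end{proof}

\section{Context unification}\label{sec:cu}
Let $\Sigma$ be a finite signature that contains a constant. Terms are built from the letters of $\Sigma$, individual variables $x,y,\ldots$ of arity $0$ and context variables $X,Y,\ldots$ of arity $1$. The word \emph{variable} covers both kinds, and we write $X$ when the kind does not matter. A \emph{system} is a finite list of equations $u=v$ between terms. Its \emph{size} is the total number of nodes of all sides. It has \emph{parameters} $(d,\nu,s)$ if it has $d\ge1$ distinct variables, $\nu$ occurrences of variables and size $s$.

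The input equation is written with brackets, and its symbols are given in any binary prefix code that tells letters from variables. The input also says whether $\Sigma$ has a letter of arity at least $2$. By Lemma~\ref{lem:signature} below, nothing else about the letters absent from the equation is relevant.

\subsection{Solutions}
A \emph{solution} $S$ gives each variable a \emph{value}, a ground term or a ground context according to its kind, so that $S(u)=S(v)$ for every equation. The trees $S(u)$, one per equation, form the \emph{solution forest} $T$. The \emph{size} of $S$ is the size of $T$, and $S$ is \emph{minimal} if no solution is smaller.

The forest $T$ has two \emph{readings}, by the left and by the right sides. Each reading partitions its nodes into \emph{explicit} nodes, which come from letters of the system, and \emph{copies} of values, one for each occurrence of a variable.

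A minimal solution stays minimal when we substitute its value for one variable, and also when we delete the equations without variables.

\subsection{A fixed signature}
Let $\Sigma_0$ consist of a constant $a$, unary letters $\#,0,1$ and, only if $\Sigma$ has a letter of arity at least $2$, a binary letter $f$. Levy and Villaret~\cite{LV} reduced context unification to a signature with one binary letter. We need a variant of their reduction that is linear and adds no variables.

Let $c_h\in\{0,1\}^*$ be the code of a letter $h$. Put $\langle\rangle=a$, $\langle t\rangle=t$ and $\langle t_1,\ldots,t_r\rangle=f(t_1,\langle t_2,\ldots,t_r\rangle)$ for $r\ge2$. Define $\enc(\Omega)=\Omega$ and
\[
\enc(h(t_1,\ldots,t_r))=\#\,c_h\langle\enc(t_1),\ldots,\enc(t_r)\rangle,\qquad
\enc(x)=\#x,\qquad \enc(Xt)=\#X\enc(t).
\]
For an equation $E$ and a set $Z$ of its context variables, let $E_Z$ be obtained by deleting the variables of $Z$ and applying $\enc$ to both sides. If $E$ has $m$ bits then $E_Z$ has $\Oh(m)$ bits, and it is computable from $E$ and $Z$ in logarithmic space.

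\begin{lemma}\label{lem:signature}
The equation $E$ is satisfiable over $\Sigma$ if and only if some $E_Z$ is satisfiable over $\Sigma_0$. A solution of $E_Z$ of size $N$ yields a solution of $E$ of size at most $(k+1)N$, where $k$ is the maximal arity in $\Sigma$.
\end{lemma}
\begin{proof}
Given a solution of $E$, let $Z$ be the set of variables with value $\Omega$. Encode the other values, using arbitrary codes for the letters absent from $E$, and remove the leading $\#$. This solves $E_Z$.

Conversely, take a ground term or context over $\Sigma_0$ with root $\#$. Cut all edges that enter a $\#$ or the hole. Replace each resulting part of the form $\#\,c_h\langle\cdot,\ldots,\cdot\rangle$ that encodes a letter $h$ of $E$ by $h$. Replace any other part with $r$ outgoing edges by a fixed pattern over $\Sigma$ with $r$ argument places. For $r=0$ this is a constant, and for $r=1$ the empty context. For $r\ge2$ the part contains at least $r-1$ letters $f$, so $k\ge2$, and we use $r-1$ letters of arity $k$ padded with constants.

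In $E_Z$ every variable has its own $\#$ directly above it, and its argument begins with $\#$. So each part of an evaluated side either encodes an explicit letter of $E$ or lies within one copy of some $\#S(X)$. Thus decoding each $\#S(X)$, and giving the variables of $Z$ the value $\Omega$, yields a solution of $E$ of the claimed size.
\end{proof}

From now on all systems are over $\Sigma_0$, unless stated otherwise. An equation $c=c'$ between contexts abbreviates the two equations $c\,a=c'a$ and $c\,\#a=c'\#a$. They do force the values of $c$ and $c'$ to be equal. Holes at incomparable positions would give $a=\#a$, and one hole strictly above the other would make $a$ a proper subterm of itself.

\subsection{Properties of solutions}
Given a solution and a threshold $\theta$, let $R(\theta)$ be the least number $R\ge\theta$ such that every $\theta$-periodic context occurring in $T$ has size at most $R$. The following lemma refines the bound on the exponent of periodicity~\cite{SSSexp}. The method, a reduction to linear Diophantine equations, is that of~\cite{KP,SSSexp}.

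\begin{lemma}\label{lem:period}
Let $S$ be a minimal solution of a system with parameters $(d,\nu,s)$ and let $\theta\ge s$. If exactly $j$ variables have values of size at most $R(\theta)$, then
\[
R(\theta)\le(2d)^{\Oh(d)}\,\nu^{3j+2}\,\theta .
\]
\end{lemma}
\begin{proof}
Put $R=R(\theta)$; we may assume that $R>3\theta$. Take a $\theta$-periodic context of size $R$ that occurs in $T$. Let $p$ be the Lyndon conjugate of the primitive root of its period. Then $p$ is an unbordered word~\cite{Lothaire}, $|p|\le\theta$, and a power of $p$ of size at least $R-2\theta$ occurs in $T$.

Call an occurrence of $p$, in $T$ or in a value, \emph{deep} if its argument there has size at least $|p|$. For the threshold $|p|$, the spine of a deep occurrence in $T$ is a path of links whose labels spell $p$. As $p$ is unbordered, distinct deep occurrences are disjoint. A maximal sequence of deep occurrences, each directly below the previous one, is called a \emph{run} in $T$ and a \emph{segment} in a value. Its \emph{exponent} is the number of these occurrences. Every run has size at most $R$, and some run has size at least $R-3\theta$.

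Every copy of a segment lies in a run. A segment is \emph{open} if some copy of it is not a whole run.

\begin{clm}
Every value has at most three open segments.
\end{clm}
\begin{proof}
Suppose that in some copy of $S(X)$ a segment $\sigma$ is extended by a deep occurrence $o$ of $T$. Then $o$ is not a deep occurrence in $S(X)$, and it is disjoint from all segments of this copy.

Let $o$ be directly below $\sigma$. Then either the position of the hole of $S(X)$ belongs to $o$, or the argument of $o$ contains this position and fewer than $|p|$ nodes of the copy. In both cases $\sigma$ is the lowest segment that has the hole in its argument.

Let $o$ be directly above $\sigma$. Its argument contains $\sigma$, so $o$ cannot be contained in the copy. If $o$ contains the parent of the root of the copy, then all other segments lie in the argument of $\sigma$. At most one segment has this property.

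Otherwise a side term of $o$ contains the position of the hole. Then $\sigma$ is off the spine of $S(X)$. The lowest spine node $w_\sigma$ above $\sigma$ belongs to $o$, so every other segment in the subtree of $w_\sigma$ lies in the argument of $\sigma$. Suppose that $\sigma\ne\sigma'$ both have this property, with $w_\sigma$ not below $w_{\sigma'}$. Then $\sigma'$ lies in the argument of $\sigma$. Hence $w_{\sigma'}=w_\sigma$, and so $\sigma$ lies in the argument of $\sigma'$, which is impossible.
\end{proof}

In one reading, at most $s/|p|+3\nu\le4\nu\theta/|p|$ deep occurrences of $T$ lie outside the copies of segments. Indeed, at most $s/|p|$ of them consist of explicit nodes, and at most $2\nu$ contain an edge leaving a copy. Each remaining one lies in a copy, and its argument contains the hole and fewer than $|p|$ nodes of that copy. There is at most one such occurrence per copy.

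Introduce an unknown $z_\sigma$ for each of the at most $3d$ open segments. In a given reading, a run is either a copy of a segment that is not open, or its exponent is given by a form $\sum_\sigma a_\sigma z_\sigma+b$. Here $a_\sigma$ counts the copies of $\sigma$ in the run, and $b\le4\nu\theta/|p|$. We have $a_\sigma\le\nu$ and $\sum_\sigma a_\sigma\le3\nu$. A value of size greater than $R$ does not fit in a run, so for its segments $a_\sigma\le2$ by $(*)$.

Equate all forms that take equal values at the true exponents $z^0$, obtaining a linear system $Az=r$. Let $z\le z^0$ be any of its solutions in natural numbers. If $e$ is the value of a form at $z^0$, let $\phi(e)$ be the value of this form at $z$; otherwise let $\phi(e)=0$. Change the exponent of each open segment $\sigma$ to $z_\sigma$, and the exponent $e$ of any other segment to $\phi(e)$. In both readings this replaces each run $p^e$ of $T$ by $p^{\phi(e)}$. So we obtain a solution, and $\phi(e)\le e$ for all $e$. By the minimality of $S$ we have $z=z^0$, and the exponent of every run is the value of a form.

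Let $\Delta\ge1$ bound the absolute values of the subdeterminants of $[A\ r]$. We use the standard decomposition of the polyhedron $\{z\ge0:Az=r\}$, see~\cite[Chapter~17]{Schrijver}. The point $z^0$ is a convex combination of vertices plus a nonnegative combination of at most $3d$ vectors $y\ge0$ with $Ay=0$. These vectors are integral, and their entries, like those of the vertices, are at most $\Delta$. Their coefficients are less than $1$, since otherwise $z^0-y$ would be a smaller solution. So all entries of $z^0$ are at most $(3d+1)\Delta$.

By the bounds on the columns, we can take $\Delta=(3d+1)!\,2^{3d}\nu^{3j}\cdot4\nu\theta/|p|$. Every run thus has size at most
\[
3\nu(3d+1)\Delta|p|+4\nu\theta\le(2d)^{\Oh(d)}\nu^{3j+2}\theta,
\]
and the lemma follows.
\end{proof}

\section{Cutting a solution}\label{sec:cut}
Throughout this section $E$ is a system with parameters $(d,\nu,s)$ in which every equation contains a variable, and $S$ is a solution of size $N$. We fix $\theta\ge100s$ and put $R=R(\theta)$ and $M=100R$. We assume that
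\begin{equation}\label{eq:large}
\text{every value has size greater than } c_0dR .
\end{equation}
The absolute constant $c_0\ge100$ is chosen in Lemma~\ref{lem:pieces}. The constants hidden in the $\Oh$-notation are absolute and do not depend on $c_0$.

\subsection{Links inside a value}
A node of $S(X)$ is \emph{big} if its subtree in $S(X)$ has size at least $\theta$. If $X$ is a context variable, the \emph{pivot} is the lowest big node on the spine, and the \emph{tail} consists of the nodes strictly between the pivot and the hole. A node is \emph{firm} if it is not the pivot and has exactly one big child.

In any copy of $S(X)$, every big node is heavy, and every heavy node is big or belongs to the tail. This has the following consequences.
\begin{itemize}
\item A node with two big children is a fork in every copy. The only other node that can be a fork is the pivot.
\item A firm node is a link in every copy, always with the same label. The only other nodes that can be links are the pivot and the tail nodes.
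\item When a tail node is a link, its heavy child is on the spine, so its label does not depend on the copy. The same holds for the pivot, unless it has a big child off the spine. In that case, whenever the pivot is a link, this big child is the heavy one, but the label may depend on the copy.
\end{itemize}
So each possible link has only one possible heavy child. The possible links therefore form disjoint downward paths of $S(X)$, which we call \emph{tracks}. Each track spells a text, with a wildcard at the pivot in the exceptional case above.

A \emph{ray} is a maximal path of firm nodes together with one of its ends, the \emph{origin}, which must be the root of $S(X)$ or adjacent to the pivot. A value has at most three rays.

\subsection{The choice of cuts}
For every ray of size at least $4M$, apply Lemma~\ref{lem:marker} to its part between the distances $2M$ and $4M$ from the origin. This gives at most $3d$ markers, each of size at most $M$.

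Let $\mu=\alpha\gamma\beta$ be one of them, of scale $\kappa$. A \emph{match} of $\mu$ is a path of links of $T$ whose labels spell $\mu$. By Lemma~\ref{lem:sparse}(i), matches on the same path of links start more than $\kappa$ apart. Hence each link belongs to at most $85$ matches. Moreover, there are at most $N/\theta$ matches, because their shortest prefixes of size at least $\theta$ are disjoint.

The label of an explicit link consists of explicit nodes, since a side term containing a copy would be heavy. So the positions of $\gamma$ that fall on an explicit node, in some match and some reading, have total size at most $85s<\theta\le|\gamma|$. Fix a position of $\gamma$ that never falls on an explicit node, and \emph{mark} the node at this position in every match of $\mu$.

Let $K$ consist of the forks of $T$ and the nodes marked for any of the markers. A \emph{branching} is a letter of $E$ with two children and a variable in the subterm of each of them.

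\begin{lemma}\label{lem:cuts}
The set $K$ is closed and $|K|\le4dN/\theta$. In each reading, its explicit nodes are exactly the branchings.
\end{lemma}
\begin{proof}
All nodes of $K$ are heavy, and the lowest common ancestor of two incomparable heavy nodes is a fork. There are at most $N/\theta$ forks and $3dN/\theta$ marked nodes. No marked node is explicit. Finally, a subterm of $E$ evaluates to a term of size at least $\theta$ if and only if it contains a variable.
\end{proof}

\subsection{Stable and unstable nodes}
A node of $S(X)$ is \emph{stable} if it belongs to $K$ in every copy, in both readings. It is \emph{unstable} if it belongs to $K$ in some copies but not in all. The point of the construction is that the next bound does not depend on $\nu$.

\begin{lemma}\label{lem:unstable}
Every value has $\Oh(d)$ unstable nodes. Each of them is the pivot, a tail node, or a node of a ray within distance $M$ of its origin.
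\end{lemma}
\begin{proof}
Let $w$ be an unstable node other than the pivot. In some copy it is marked by a match of a marker $\mu=\alpha\gamma\beta$, say of scale $\kappa$. If this match consisted of firm nodes of the copy, it would be a match in every copy, and $w$ would be stable. So the match contains the parent of the root of the copy, the pivot or a tail node. A path of links can leave a maximal path of firm nodes only through the parent of the root or through the pivot. As $|\mu|\le M$, the second claim follows.

The part of the match inside the copy lies on one track. It is within distance $85\kappa$ of the root or of the pivot, or it is inside the tail, whose size is less than $\theta$. So for a fixed $\mu$ it lies in one of three fixed texts of size $\Oh(\kappa)$.

The node $w$ lies in $\gamma$. If both the path of $\alpha$ and the path of $\beta$ left the copy, the match would contain the whole spine. This would give $|S(X)|\le|\mu|\le M$, contrary to~\eqref{eq:large}. Thus $\alpha$ or $\beta$ occurs in one of the three texts, and this occurrence determines $w$. By Lemma~\ref{lem:sparse}(ii) there are $\Oh(1)$ such occurrences. It remains to sum over the at most $3d$ markers.
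\end{proof}

Let $K_X$ consist of the stable and unstable nodes of $S(X)$, together with the pivot and the hole if $X$ is a context variable. This set is closed. Indeed, each of its nodes is big, a tail node or the hole. So the lowest common ancestor of two incomparable ones is the pivot or has two big children, and in the latter case it is stable.

The blocks of $S(X)$ with respect to $K_X$ are its \emph{pieces}. A piece is \emph{inner} if it is bounded from above and all nodes that bound it are stable; the hole does not count as stable. The other pieces are \emph{outer}. Every copy of an inner piece is a block of $T$ with respect to $K$.

\begin{lemma}\label{lem:pieces}
Every value has $\Oh(d)$ outer pieces, each of size $\Oh(R)$. If $c_0$ is large enough, every value has a stable node.
\end{lemma}
\begin{proof}
Except for the topmost piece, an outer piece is bounded by the hole, the pivot or an unstable node. So the first bound follows from Lemma~\ref{lem:unstable}.

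A piece contains neither the pivot nor a node with two big children. Hence its big nodes form a downward path from its root, and all of them, except perhaps the last, are firm. The piece consists of the labels of these firm nodes and fewer than $2\theta$ other nodes.

Consider an outer piece that has firm nodes. It is not bounded by the hole or by a tail node, as such pieces have no big nodes. So it starts at the root, or it is bounded by the pivot or by a firm unstable node. By Lemma~\ref{lem:unstable}, its firm nodes form a part of a ray that comes closer than $2M$ to the origin. Every ray of size at least $4M$ has a stable marked node between the distances $2M$ and $4M$, and the piece cannot contain that node. So this part of the ray has size at most $4M$, and the piece has size $\Oh(R)$.

If a value has no stable node, all its pieces are outer, and so its size is $\Oh(dR)$. For a large enough $c_0$ this contradicts~\eqref{eq:large}.
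\end{proof}

\subsection{The local system}
The \emph{skeleton} of $X$ is obtained from $S(X)$ by keeping the nodes of $K_X$ and replacing each piece, even an empty one, by a single node. An outer piece becomes a new variable of the appropriate kind, named from a fixed list of $\Oh(d^2)$ names. An inner piece $b$ becomes a symbol $[b]$.

Substitute the skeletons for the variables of $E$. On both sides, every node of $K$ now appears as a letter. Cutting at these letters gives blocks that correspond one to one to the blocks of $T$. Such a block either is a single symbol $[b]$ or contains no symbol of this form. In the latter case we call it an \emph{expression}, and we say that it \emph{represents} the corresponding block of $T$.

\begin{definition}
The \emph{local system} $C$ consists of all equations $e=e'$ between expressions that represent equal terms or equal contexts.
\end{definition}

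The occurrences of variables and the branchings form a closed set in the sides of $E$. We call its blocks the \emph{cores}. There are $\Oh(\nu)$ cores, they are ground terms or contexts of size at most $s$, and they depend neither on $S$ nor on $\theta$. A \emph{shape} is a term with at most two slots, of arity $0$ or $1$, that are to be filled with cores.

\begin{lemma}\label{lem:local}
The local system has the following properties.
\begin{enumerate}[\upshape(a)]
\item There are $\poly(d)$ shapes, each of size $\Oh(d)$, such that every side of $C$ is one of these shapes filled with cores.
\item The system $C$ has a solution whose values have size $\Oh(R)$.
\item If $C$ has a solution whose values have size at most $B$, where $B\ge s$, then $E$ has a solution of size $\Oh(d^2BN/\theta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Every copy of a skeleton is connected and, by Lemma~\ref{lem:pieces}, contains a node of $K$. If it meets an expression then, as in $(*)$, it contains a node that bounds this expression. So an expression meets at most two copies of skeletons.

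Its part in one such copy is connected. The part consists of new variables and of nodes of $K_X$ that are not stable, so it has size $\Oh(d)$. It is determined by $X$, by its top node and by the node of the skeleton, if any, that bounds the expression from below. There are $\Oh(d^3)$ possibilities.

By Lemma~\ref{lem:cuts} no core is cut, so the rest of the expression consists of whole cores. Each of them hangs at the hole of one of those copies or starts at the top of the expression. If a core starts at the top and does not hang at a hole, then no skeleton bounds the expression from above, and only one copy is involved. Thus there are at most two cores. The at most four parts can be put together in $\Oh(1)$ ways. Applying a context to $a$ or to $\#a$ changes these counts only by constant factors.

(b) Give each new variable the outer piece that it replaced, and use Lemma~\ref{lem:pieces}.

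(c) Let $S'$ be such a solution, and let $b$ be a term or context that is a block of $T$. If some expression $e$ represents $b$, put $\Phi(b)=S'(e)$; this does not depend on the choice of $e$. Otherwise let $\Phi(b)$ be $a$ or $\Omega$, according to the kind of $b$. Define a new value of $X$ by evaluating its skeleton, with $S'$ for the new variables and $\Phi(b)$ for $[b]$.

Both readings now give the same forest, namely $T$ with every block $b$ replaced by $\Phi(b)$. So we have a solution of $E$. Every tree of $T$ contains a node of $K$, so there are at most $3|K|$ blocks. Each $\Phi(b)$ has size $\Oh(dB)$ by (a), and Lemma~\ref{lem:cuts} gives the bound.
\end{proof}

\section{Size of minimal solutions}\label{sec:size}
We apply Lemma~\ref{lem:local} twice. The first application gives a bound in terms of the number of occurrences of variables. The second uses this bound for a small subsystem of the local system.

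\subsection{Few occurrences of variables}
\begin{lemma}\label{lem:occurrences}
There is a nondecreasing function $G(\nu)=2^{2^{\poly(\nu)}}$ such that every satisfiable system with parameters $(d,\nu,s)$ has a solution of size at most $G(\nu)\,s$.
\end{lemma}
\begin{proof}
Let $S$ be a minimal solution. It suffices to show that some value has size at most $2^{2^{\poly(\nu)}}s$. Substituting it multiplies the size of the system by a factor of the same form, and after at most $\nu$ such steps the system is ground.

Delete the equations without variables and let $N$ be the size of $S$. Since $d\le\nu$, Lemma~\ref{lem:period} gives $\Lambda=2^{\poly(\nu)}$ such that $R(\theta)\le\Lambda\theta$ for all $\theta\ge s$.

By Lemma~\ref{lem:local}(a), a local system has $\poly(\nu)$ distinct sides. Each side is written with $\Oh(d)$ symbols, taken from $\Sigma_0$, the $\Oh(d^2)$ names of variables and the $\Oh(\nu)$ cores. So at most $H=2^{\poly(\nu)}$ different local systems arise, over all thresholds.

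Let $D$ be a large constant multiple of $\nu^2\Lambda$, and put $\theta_i=100sD^i$ for $0\le i\le H$. Suppose that every value is larger than $c_0d\Lambda\theta_H$. Then~\eqref{eq:large} holds for every $\theta_i$, and two thresholds $\theta_i<\theta_{i'}$ give the same local system. By Lemma~\ref{lem:local}(b) for $\theta_i$, this system has a solution with values of size $\Oh(\Lambda\theta_i)$. By Lemma~\ref{lem:local}(c) for $\theta_{i'}$, the original system has a solution of size $\Oh(d^2\Lambda N/D)$. This is less than $N$, a contradiction.
\end{proof}

\subsection{Few equations suffice}
\begin{lemma}\label{lem:test}
There is $\nu_0=\poly(d)$ such that every local system has the same solutions as one of its subsystems with at most $\nu_0$ occurrences of variables and size at most $\nu_0s$.
\end{lemma}
\begin{proof}
Number the letters of $\Sigma_0$ by $i\in\{1,\ldots,5\}$ and map the letter $i$ to the matrix $\left(\begin{smallmatrix}6&i\\0&1\end{smallmatrix}\right)$. This embeds $\Sigma_0^*$ into the monoid of $2\times2$ matrices. So two ground terms are equal if and only if their prefix (Polish) notations have equal matrices.

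Fix a shape and a substitution. A core contributes at most two words to the prefix notation, one before and one after its argument. Padding with empty words, we can write the matrix of the filled shape as
\[
A_0M_1A_1M_2A_2M_3A_3M_4A_4 .
\]
Here the $M_i$ depend only on the shape and the cores, and the $A_i$ only on the shape and the substitution. This product is a linear function of $M_1\otimes M_2\otimes M_3\otimes M_4\in\mathbb Q^{256}$.

Thus each equation between two given shapes has a vector in $\mathbb Q^{512}$ that does not depend on the substitution. A substitution satisfies the equation if and only if this vector lies in the kernel of a linear map, which depends only on the substitution and the two shapes. For each pair of shapes keep at most $512$ equations whose vectors span those of the others. The kept equations imply all equations, and Lemma~\ref{lem:local}(a) gives the bounds.
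\end{proof}

\subsection{Few variables}
\begin{theorem}\label{thm:size}
There is a function $g(d)=2^{2^{\poly(d)}}$ such that every satisfiable system over $\Sigma_0$ with parameters $(d,\nu,s)$ has a solution of size at most
\[
g(d)\,\nu^{6d}\,s .
\]
Every satisfiable equation with $n$ symbols and $d$ distinct variables, over a signature of maximal arity $k$, has a solution of size at most $(k+1)\,g(d)\,n^{6d+2}$.
\end{theorem}
\begin{proof}
Let $S$ be a minimal solution and disregard the equations without variables. Put $B=G(\nu_0)\nu_0s$ and $\theta=cd^2B$, where $c\ge100$ is a large absolute constant, and let $R=R(\theta)$.

Suppose that~\eqref{eq:large} holds. The local system is satisfiable by Lemma~\ref{lem:local}(b). Apply Lemma~\ref{lem:occurrences} to the subsystem from Lemma~\ref{lem:test}, and give the value $a$ or $\Omega$ to the variables absent from this subsystem. We get a solution of the whole local system with values of size at most $B$. For a large enough $c$, Lemma~\ref{lem:local}(c) then gives a solution smaller than $S$, a contradiction.

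So the number $j$ of variables with values of size at most $c_0dR$ is at least $1$. At most $j$ values have size at most $R$, hence $R\le(2d)^{\Oh(d)}\nu^{3j+2}\theta$ by Lemma~\ref{lem:period}. Substitute these $j$ values. The size of the system becomes at most
\[
s+\nu c_0dR\le g_1(d)\,\nu^{3j+3}s\le g_1(d)\,\nu^{6j}s
\]
for a nondecreasing function $g_1(d)=2^{2^{\poly(d)}}$. Repeat this until no variable is left. The numbers $j$ sum to $d$, so the final ground system has size at most $g_1(d)^d\nu^{6d}s$. This bounds the size of $S$.

For the second claim, encode the symbols with $\Oh(\log n)$ bits each and use Lemma~\ref{lem:signature}. Then $\nu\le n$ and $s=\Oh(n^2)$, and the constant is absorbed by $g$.
\end{proof}

The exponent must be linear in $d$. The system $X_1a=\#^ta$ and $X_{i+1}a=X_i^ta$ for $1\le i<d$ has size $\Oh(dt)$, and all its solutions have size at least $t^d$.

\section{Main algorithms}\label{sec:main}
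\subsection{Linear space}
We use the following facts about the nondeterministic algorithm \textsf{ContextEqSat} of Je\.z~\cite[Theorem~2 and Section~6]{Jez}. It stores one equation and repeatedly applies three steps to it, until the equation is trivial.
\begin{itemize}
\item In the \emph{chain step} it replaces each $X$ by $b^\ell Xc^r$ and each $x$ by $b^\ell x$. The unary letters $b,c$ and the positive exponents are guessed for each variable, and either power may be absent. It then deletes the context variables guessed to be empty, and replaces the maximal powers of unary letters by fresh letters, equal powers by equal letters.
\item The \emph{pair step} and the \emph{leaf step} insert $\Oh(k)$ symbols at each occurrence of a variable, and replace patterns of $\Oh(k)$ letters by fresh letters. They store no exponents.
\item No step increases the maximal arity or makes an unsatisfiable equation satisfiable.
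\item If the input has size $n$ and a solution of size $N$, then some run accepts after $\Oh(\log N)$ steps. In this run the stored equation has $\Oh(nk)$ symbols and the exponents have $\Oh(nk)$ bits.
\end{itemize}
The exponents can be avoided in the same way as for word equations~\cite{JezWords}.

\begin{lemma}\label{lem:nlogn}
Satisfiability of systems of size $n$ over $\Sigma_0$ can be decided in nondeterministic space $\Oh(n\log n)$.
\end{lemma}
\begin{proof}
We first merge the equations $u_i=v_i$, for $1\le i\le t$, into one equation of size $\Oh(n)$. If $f\in\Sigma_0$, take $\langle u_1,\ldots,u_t\rangle=\langle v_1,\ldots,v_t\rangle$. Otherwise replace each individual variable by a fresh context variable applied to $a$, and treat the sides as words. Equate
\[
(u_10u_20\cdots0u_t)(u_11u_21\cdots1u_t)
\]
with the same word built from the $v_i$. Under any substitution the two halves have equal lengths and differ exactly at the separators. So this equation is equivalent to the system.

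Run \textsf{ContextEqSat}, renumbering the symbols after each step. As $k\le2$, the equation takes $\Oh(n\log n)$ bits, and so do the pair and leaf steps. Runs that exceed this space are rejected.

In the chain step we treat the exponents as unknowns. The length of each maximal power is then a linear form in them. We guess a partition of the maximal powers into classes, each over a single letter, and equate the lengths of consecutive members of each class. If this linear system is solvable in positive integers, we replace each class by its own fresh letter. This creates no false solutions, as the fresh letters can be expanded according to a solution of the linear system. The partition by true lengths reproduces the original step.

After shifting the unknowns by $1$, we must solve $Az=r$ in natural numbers, where the absolute values of all entries of $A$ and $r$ sum to $\Oh(n)$. Guess the vector $\varepsilon$ of the last bits of $z$, check that $r-A\varepsilon$ is even, and replace $r$ by $(r-A\varepsilon)/2$. Repeat, and accept when $r=0$. The entries of $r$ stay $\Oh(n)$, so $\Oh(n\log n)$ bits suffice.
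\end{proof}

The logarithmic factor is removed by compressing the input. The compression is the familiar one that gives tree grammars of size $\Oh(n/\log n)$, see~\cite{GHJLN}.

\begin{theorem}\label{thm:linear}
Context unification is in nondeterministic space $\Oh(m)$, where $m$ is the number of bits of the input.
\end{theorem}
\begin{proof}
Guess $Z$ and compute $E_Z$. Let the weight of a node be the number of bits of its symbol, so that the total weight is $\Oh(m)$. Put $\tau=\lceil\epsilon\log m\rceil$ for a small constant $\epsilon>0$.

Process the nodes bottom-up. Select a node if it has weight at least $\tau$ together with the unselected nodes below it that are not separated from it by a selected node. These sets are disjoint for different selected nodes, so $\Oh(m/\tau)$ nodes are selected. Close the selected set. There are $\Oh(m/\tau)$ blocks, each of weight less than $\tau$. A block is described by $\Oh(\tau)$ bits, so for a small enough $\epsilon$ there are $\Oh(\sqrt m)$ different blocks.

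Introduce a variable $Y_b$ for each different block $b$, replace the blocks by these variables, and add the equations $Y_b=b$. The new system is satisfiable if and only if $E_Z$ is. Its size is
\[
n'=\Oh(m/\log m+\sqrt m\log m)=\Oh(m/\log m).
\]
The construction uses $\Oh(1)$ bits per node, the list of different blocks and a few counters, so it fits in $\Oh(m)$ bits. Lemma~\ref{lem:nlogn} decides the new system in space $\Oh(n'\log n')=\Oh(m)$, and Lemma~\ref{lem:signature} completes the proof.
\end{proof}

The standard simulations of nondeterministic space give the following.

\begin{corollary}
The satisfiable context equations form a context-sensitive language. It can be decided deterministically in space $\Oh(m^2)$, and also in time $2^{\Oh(m)}$.
\end{corollary}

\subsection{Logarithmic space}
Theorem~\ref{thm:size} leaves exponentially many candidate solutions, even for a fixed $d$. We show that it is enough to try the candidates described by $\Oh(d)$ numbers.

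Write the equation $E_Z$ in prefix notation. An individual variable becomes a word variable. A subterm $Xt$ becomes $X'\,t\,X''$, where $X'$ and $X''$ are word variables. This gives a word equation with $q\le2d$ variables. The solutions of $E_Z$ correspond to its \emph{well-formed} solutions, in which each $x$ and each $X'aX''$ evaluates to the prefix notation of a term.

Let $\lambda$ assign lengths to the word variables so that both sides get the same length. Form a graph on the positions of the resulting word. Two positions are adjacent if they are the same position of the same variable in two of its occurrences, on either side. Call $\lambda$ \emph{consistent} if no component contains two different explicit letters, and call a component \emph{free} if it contains none. For a consistent $\lambda$, let $S_\lambda$ be the solution that fills each free component with its own new letter and every other component with its explicit letter. Each solution with the lengths $\lambda$ is the image of $S_\lambda$ under a letter-to-letter morphism. Here and below, morphisms fix $\Sigma_0$.

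The next lemma is a form of Lentin's description of principal solutions, see~\cite[Chapter~9]{Lothaire}.

\begin{lemma}\label{lem:principal}
Every solution $S$ of a word equation with $q$ variables equals $\psi\circ S_\lambda$, where $\lambda$ is consistent and has at most $q$ free components, and $\psi$ is a non-erasing morphism.
\end{lemma}
\begin{proof}
We find a solution $S_0$ with at most $q$ new letters and two properties: $S=\psi\circ S_0$ for a non-erasing $\psi$, and every solution with the lengths $\lambda$ of $S_0$ is a letter-to-letter image of $S_0$. Then $S_0$ and $S_\lambda$ are images of each other, so they agree up to renaming.

We use induction on $q+\sum_X|S(X)|$. If some value is empty, delete its variable. Otherwise cancel the longest common prefix of the two sides. If nothing remains, let $S_0$ give each variable its own new letter.

In the remaining case the sides begin with different symbols $X$ and $Y$, where $X$ is a variable and $S(Y)$ is a prefix of $S(X)$. Replace $X$ by $YX$ and shorten $S(X)$ accordingly. Let $S_0'$ be given by induction. Put $S_0(X)=S_0'(YX)$ and keep the other values. In any solution with the lengths of $S_0$, the value of $Y$ is a prefix of that of $X$. Such a solution therefore comes from a solution of the new equation with the lengths of $S_0'$, and both properties follow.
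\end{proof}

Prefix notations are recognised with one counter. It starts at $1$, must be positive before each letter, changes by the arity of the letter minus $1$, and must end at $0$. So the effect of a nonempty word $w$ is given by two numbers: the least value $i$ of the counter from which $w$ can be read, and the value $j$ that is then left. We have $1\le i\le|w|$ and $0\le j\le|w|+1$. The word
\[
w_{i,0}=a^i,\qquad w_{i,j}=a^{i-1}\#f^{j-1}\quad(j\ge1)
\]
has the same effect. If $f\notin\Sigma_0$ then $j\le1$, so this word is over $\Sigma_0$.

\begin{algorithm}[H]
\caption{Checking the satisfiability of an equation $E$ with $d$ variables}\label{alg:few}
\begin{algorithmic}[1]
\State let $N\ge m$ be a bound from Theorem~\ref{thm:size} that is valid for all $E_Z$
\For{each set $Z$ of context variables}
\For{each consistent $\lambda$ with entries at most $N$ and at most $2d$ free components}
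\For{each $\psi$ that maps the new letters to words $w_{i,j}\in\Sigma_0^*$ with $i,j\le N+1$}
\If{$\psi\circ S_\lambda$ is well-formed} \Return YES
\EndIf
\EndFor
\EndFor
\EndFor
\State \Return NO
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:log}
Algorithm~\ref{alg:few} decides context unification. On an input with $m$ bits and $d\ge1$ distinct variables it can be implemented in deterministic space $\Oh(d^2\log m)+2^{\poly(d)}$.
\end{theorem}
\begin{proof}
Every $\psi\circ S_\lambda$ solves the word equation. If it is well-formed, then $E_Z$ is satisfiable, and so is $E$ by Lemma~\ref{lem:signature}.

Conversely, let $E$ be satisfiable. By Lemma~\ref{lem:signature} and Theorem~\ref{thm:size}, some $E_Z$ has a solution of size at most $N$. Write its prefix notation as $\psi\circ S_\lambda$, using Lemma~\ref{lem:principal}. As $\psi$ is non-erasing, the entries of $\lambda$ and the lengths of the images of the new letters are at most $N$. Replace each image by the word $w_{i,j}$ with the same effect. The solution stays well-formed, and the algorithm tries it.

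The loops store $\Oh(d)$ numbers of $\Oh(\log N)$ bits. Neither $E_Z$ nor the graph is stored. The graph has $\Oh(mN)$ vertices, and adjacency can be computed from $E$, $Z$ and $\lambda$ in space $\Oh(\log N)$. Undirected connectivity is in logarithmic space~\cite{Reingold}. So in space $\Oh(\log N)$ we can test consistency, number the free components by their leftmost positions, and compute any given letter of $S_\lambda$. The counter in the test of well-formedness is $\Oh(N^2)$. The total space is $\Oh(d\log N)$, and $\log N=\Oh(d\log m)+2^{\poly(d)}$.
\end{proof}

\begin{corollary}
For every fixed $d$, the satisfiability of context equations with $d$ variables, and in particular of word equations with $d$ variables, can be decided in deterministic logarithmic space, and so in time $m^{\Oh(d^2)}$.
\end{corollary}

Since \textsf{ContextEqSat} needs $\Oh(\log N)$ steps of polynomial cost, Theorem~\ref{thm:size} also places context unification in nondeterministic time $2^{\poly(d)}\poly(m)$. Thus the equations with at most $(\log m)^{\epsilon}$ distinct variables form a problem in $\NP$, for some constant $\epsilon>0$. The whole problem would be in $\NP$ if $g$ could be taken singly exponential. Our proof does not give this: the second exponential comes from the pigeonhole argument in Lemma~\ref{lem:occurrences}.

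\end{document}
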